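\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Attracted point processes with application to random matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We treat random matching as a problem of particle dynamics. Place $n$ red and $n$
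blue independent uniform points on a sphere, let each point be attracted by all
points of the other colour through the Coulomb force, and match two points when
they collide. Holden, Peres and Zhai posed the analysis of this rule as an open
problem, the apparent obstacle being that moving points do not stay uniform. We
show that they do. In every dimension $d\geq2$, the survivors are exactly i.i.d.\
uniform at all times, the waiting times between collisions are independent
exponential variables, and the meeting points are i.i.d.\ uniform. The resulting
matching has a cost of optimal order. On the two-dimensional sphere of area $n$,
the mean distance between partners is asymptotic to $\sqrt{(\log n)/8}$, and we
find its limit law. The same argument shows that sticky particles under Newtonian
attraction realize the additive coalescent exactly. For comparison, we also lower
the bound on the mean distance in the planar greedy matching from about
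$n^{0.252}$ to $O(\log n)$.
\end{abstract}

\section{Introduction}

Random matching, the task of pairing two independent samples so that partners are
close, is a basic model in probability, in the analysis of algorithms and in
optimal transport. A matching is usually judged by the average distance between
partners. For two samples of $n$ uniform points at unit density, the smallest
possible average is of order $\sqrt{\log n}$ in dimension two \citep{AKT}, and of
order one in higher dimensions. Research on the problem has followed three main
lines.

A first line studies the optimal matching itself. \citet{CLPS} approximated the
optimal displacement by the Coulomb field of the difference of the two samples.
\citet{AST} made this rigorous for the quadratic cost in dimension two, and
\citet{AGGT} recently obtained exact asymptotics for other powers of the distance.
A second line replaces global optimization by a local rule. The standard example
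is the greedy, or stable, matching, which repeatedly pairs the closest red and blue
points. The estimates of \citet{HPPS} for this rule correspond to an average
distance of at most about $n^{0.252}$ in dimension two. A third line uses
gravitational allocation, in which space flows along the Coulomb field of a frozen
configuration \citep{NSV,CPPR}. \citet{HPZ18,HPZ21} built a matching of optimal
order on the sphere from $n$ successive allocations, moving one point at a time.

Our contribution belongs to the third line. Among their open problems, Holden,
Peres and Zhai propose to define and analyze the matching obtained when \emph{all}
particles move simultaneously, each attracted by the particles of the other
colour. They mention repulsion within a colour as a further variant. The
difficulty they point out is that the points should cease to be uniform once the
motion has started. They also ask whether the bound for the greedy matching can be
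improved.

We take our key idea from \citet{HMBL}. These authors move every point of a Poisson
process by one small step along the Coulomb force, and prove that this reduces the
variance of linear statistics. The reason is that the divergence of the force is a
constant plus a Dirac mass. An integration by parts then turns a long-range
interaction into a \emph{contact term}, in which two points sit at the same place.
They use this identity to first order in the step size, for a quadratic observable.
We reverse the sign of the force and apply the identity to all observables. The
contact term then becomes the exact law of the first collision, and the remaining
points are again uniform, so that the argument can be repeated.

Our main result, Theorem~\ref{t:main}, is an exact solution of the two-colour
attractive dynamics, for every $n$ and every dimension $d\geq2$. From it we deduce
Theorem~\ref{t:cost}: the matching has a cost of optimal order, with an explicit
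constant and limit law when $d=2$. This settles the problem of Holden, Peres and
Zhai for attractive forces. We do not treat the variant with repulsion. We also
answer their question on the greedy matching in Theorem~\ref{t:greedy}.

Section~\ref{s:background} fixes notation and recalls the Coulomb force on the
sphere. Section~\ref{s:flow} defines the attraction flow and states the main
result. Section~\ref{s:matching} gives the cost of the matching and compares it
with the greedy rule. Section~\ref{s:other} discusses sticky particles and
repulsive forces, and Section~\ref{s:conclusion} lists open questions. The proofs
are in Appendix~\ref{s:proofs}.

\section{Uniform points and their Coulomb force}\label{s:background}

\begin{remark}
Bold letters denote points, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|_p$ is
the $L^p$ norm of a random variable. Constants $C$ may change from line to line.
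They depend only on $d$ and on the parameters shown as subscripts.
\end{remark}

\subsection{The Coulomb force on the sphere}

Let $\Sph\subset\R^{d+1}$ be the round sphere of dimension $d\geq2$ and volume one.
Write $\dist$ for the geodesic distance, $r_*$ for the diameter, and $V(r)$ for the
volume of a cap of radius $r$. Set
\[
 \varphi(r)=\frac{1-V(r)}{V'(r)},\qquad
 g(\x,\y)=\int_{\dist(\x,\y)}^{r_*}\varphi(r)\dd r,\qquad
 F_\y(\x)=\nabla_\x g(\x,\y).
\]
Thus $F_\y(\x)$ is tangent at $\x$, points towards $\y$, and has norm
$\varphi(\dist(\x,\y))$. The potential $g$ is nonnegative, smooth off the diagonal,
and tends to infinity on the diagonal. We view $F$ as $\R^{d+1}$-valued. Its
derivatives of order $j\geq0$ in either variable are bounded by
$C_j\dist(\x,\y)^{1-d-j}$. For $d=2$ we have $\varphi(r)=1/(2\pi r)+O(r)$.

The formula for the divergence of a radial field gives $\operatorname{div}F_\y=1$
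away from $\y$. The inward flux through the boundary of the cap of radius $r$
around $\y$ is $1-V(r)$, which tends to $1$ as $r\to0$. Hence
\begin{equation}\label{e:contact}
 \int_\Sph\nabla f(\x)\cdot F_\y(\x)\dd\x=f(\y)-\int_\Sph f,
 \qquad f\in C^1(\Sph).
\end{equation}
This is the spherical form of the integration by parts used by \citet{HMBL}.

\subsection{Sums over independent points}

If $\mathbf Y$ is uniform on $\Sph$, the law of $F_{\mathbf Y}(\x)$ is invariant
under orthogonal maps of the tangent space at $\x$. This stays true when $F$ is
multiplied by a function of the distance. In particular, all these vectors are
centred.

We shall use two classical bounds for independent centred variables $\xi_i$ with
values in $\R^{d+1}$, due respectively to \citet{vBE} and \citet{Ros}:
\begin{align}
 \E\Big|\sum_i\xi_i\Big|^p&\leq C\sum_i\E|\xi_i|^p,&&1\leq p\leq2,\label{e:vbe}\\
 \Big\|\sum_i\xi_i\Big\|_q&\leq C_q\Big(\sum_i\E|\xi_i|^2\Big)^{1/2}
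   +C_q\Big(\sum_i\E|\xi_i|^q\Big)^{1/q},&&q\geq2.\label{e:ros}
\end{align}

\section{Attracted point processes}\label{s:flow}

We first study a general attractive system up to its first collision. We then
specialize to two colours and continue through the collisions.

\subsection{The attraction flow}

Fix masses $m_1,\dots,m_N>0$ and couplings $c_{ij}=c_{ji}\geq0$, $i\neq j$, not all
zero. The \emph{attraction flow} is
\begin{equation}\label{e:flow}
 \dot\x_i=b_i(\x_1,\dots,\x_N)
 :=\frac1{m_i}\sum_{j\neq i}c_{ij}F_{\x_j}(\x_i),\qquad 1\leq i\leq N.
\end{equation}
The field $b=(b_i)$ is smooth on the open set $\Omega\subset\Sph^N$ where
$\x_i\neq\x_j$ whenever $c_{ij}>0$. Start from $N$ i.i.d.\ uniform points. Let
$\mathsf X(t)$ be the solution and $\tau$ its maximal existence time in $\Omega$.
Put
\[
 \lambda_{ij}=c_{ij}\Big(\frac1{m_i}+\frac1{m_j}\Big),\qquad
 \Lambda=\sum_{i<j}\lambda_{ij}.
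\]

\subsection{Properties of the attracted point processes}

\begin{proposition}[Uniformity]\label{p:uniform}
For every $t\geq0$ and every measurable $\Psi\geq0$ on $\Sph^N$,
\[
 \E\big[\Psi(\mathsf X(t))\one_{\{\tau>t\}}\big]=e^{-\Lambda t}\int_{\Sph^N}\Psi .
\]
Consequently, for $p\geq1$,
\begin{equation}\label{e:occ}
 \Big\|\int_0^\tau\Psi(\mathsf X(t))\dd t\Big\|_p
 \leq\frac p\Lambda\,\|\Psi(\mathsf X(0))\|_p ,
\end{equation}
with equality for $p=1$.
\end{proposition}

\begin{proposition}[First collision]\label{p:collision}
Almost surely, $\mathsf X(t)$ has a limit as $t\uparrow\tau$, and exactly two
particles coincide in that limit. The time $\tau$, the colliding pair and the
family of $N-1$ distinct limit positions are independent. The time is exponential
with rate $\Lambda$, the pair is $\{i,j\}$ with probability $\lambda_{ij}/\Lambda$,
and the positions are i.i.d.\ uniform.
\end{proposition}

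Here the limit positions are listed in the order of the particle labels, the common
position taking the smaller of its two labels. Both propositions are proved in
Appendix~\ref{a:exact}.

\subsection{Main result}

Let $\mathbf X_1,\dots,\mathbf X_n$ (red) and $\mathbf Y_1,\dots,\mathbf Y_n$ (blue)
be i.i.d.\ uniform on $\Sph$. Starting from these points, run
\begin{equation}\label{e:two}
 \dot\x_i=\sum_jF_{\y_j}(\x_i),\qquad\dot\y_j=\sum_iF_{\x_i}(\y_j),
\end{equation}
where the sums are over the particles still present. When a red and a blue particle
collide, they are matched and removed. We call \emph{stage $k$} the period during
which $k$ particles of each colour are present. Its duration is $\tau_k$, and it
ends with a collision at a point $\mathbf Z_k$.

\begin{theorem}[Exact solution]\label{t:main}
Let $d\geq2$ and $n\geq1$. Almost surely, every collision involves exactly one red
and one blue particle, and the dynamics ends in finite time with a perfect matching
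$\pi$. Moreover:
\begin{enumerate}
\item[(i)] The variables $\tau_1,\dots,\tau_n,\mathbf Z_1,\dots,\mathbf Z_n$ are
independent. Each $\tau_k$ is exponential with rate $2k^2$, and each $\mathbf Z_k$
is uniform on $\Sph$.
\item[(ii)] The $2(k-1)$ particles left at the end of stage $k$ are i.i.d.\ uniform,
independently of $(\tau_m,\mathbf Z_m)_{m\geq k}$ and of the labels already matched.
\item[(iii)] For every $t\geq0$, given the times, places and labels of the
collisions up to time $t$, the particles present at time $t$ are i.i.d.\ uniform.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{a:exact}. We add two comments.

\begin{remark}
Computing a recombination rate as the flux of the Coulomb field goes back to
\citet{Lan}, who \emph{assumed} that the ions are uniformly spread. For
\eqref{e:two}, this assumption is true at every time and for every $n$, although
the motion is deterministic.
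\end{remark}

\begin{remark}
For a single test particle in a frozen field, Liouville's formula is the usual way
to prove that gravitational basins have equal volumes; see
\citet{NSV,CPPR,HPZ21}. Proposition~\ref{p:uniform} applies that argument in
configuration space. Proposition~\ref{p:collision} is what allows us to continue
after a collision.
\end{remark}

\subsection{Properties of the force}

By \eqref{e:occ}, estimates along trajectories reduce to estimates for independent
points. Let $S_k=\sum_{j\leq k}F_{\mathbf Y_j}(\x)$. The law of $|S_k|$ does not
depend on $\x$.

\begin{lemma}\label{l:force}
If $d\geq3$, then $\E|S_k|\leq Ck^{1-1/d}$. If $d=2$, then
$\|S_k\|_{3/2}\leq C\sqrt{k\log(k+1)}$.
\end{lemma}

This standard estimate is proved in Appendix~\ref{a:force}.

\section{Application to random matching}\label{s:matching}

\subsection{The cost of the attraction matching}

Let $\mathcal C_n=\sum_i|\mathbf X_i-\mathbf Y_{\pi(i)}|$ be the cost of the
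matching, and let $\mathcal L_n\geq\mathcal C_n$ be the total length of the $2n$
trajectories.

\begin{theorem}[Cost]\label{t:cost}
For every $d\geq2$,
\begin{equation}\label{e:length}
 \E\,\mathcal L_n=\sum_{k=1}^n\frac{\E|S_k|}{k}.
\end{equation}
If $d\geq3$, then $\E\,\mathcal C_n\leq Cn^{1-1/d}$. If $d=2$, then as $n\to\infty$,
\[
 \E\,\mathcal C_n\sim\sqrt{\frac{n\log n}{8}}
 \qquad\text{and}\qquad
 \sqrt{\frac{4\pi n}{\log n}}\;|\mathbf X_1-\mathbf Y_{\pi(1)}|
 \ \xrightarrow{\ \mathrm{law}\ }\ \big(U^{-1/2}-1\big)|G| ,
\]
where $U$ is uniform on $(0,1)$ and $G$ is an independent standard Gaussian vector
in $\R^2$.
\end{theorem}

The proof is in Appendix~\ref{a:cost}. After dilating the two-dimensional sphere to
area $n$, the mean distance between partners is asymptotic to $\sqrt{(\log n)/8}$.

\begin{remark}
These orders are the best possible for any matching. For $d=2$ this is the lower
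bound of \citet{AKT}; see \citet{AST} for compact surfaces. For $d\geq3$, the blue
point nearest to a given red point is already at mean distance of order $n^{-1/d}$.
\end{remark}

\begin{remark}
The limit law has the following origin. By \eqref{e:contact}, the smoothed
difference of the blue and red fields decays at rate $k$ during stage $k$, up to a
small error. This is the two-colour form of the damping of linear statistics found
by \citet{HMBL}. Since $k$ itself decays at rate $2k$, the field is proportional to
$\sqrt k$. Integrating it over the life of a pair that collides when $k=Un$ gives
the factor $U^{-1/2}-1$.
\end{remark}

\subsection{Comparison with the greedy matching}

The greedy rule examines all red--blue pairs in order of increasing distance, and
matches a pair if both of its points are still free. In $\R^d$, its analogue for two
independent Poisson processes of intensity one is the stable matching. Let $\xi$ be
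the distance from a typical red point to its stable partner. For $d=2$,
\citet{HPPS} proved that $\E\,\xi=\infty$ and that
$\Prob(\xi>r)\leq Cr^{-0.496\ldots}$, and they left the correct exponent open.

\begin{theorem}[Greedy matching]\label{t:greedy}
On $\Sph$, the expected number of greedy pairs at geodesic distance greater than
$r\in(0,r_*]$ is at most $\sqrt{n/(2V(r/2))}$. Hence, for $n\geq2$, the expected
greedy cost is at most $C\sqrt n\log n$ if $d=2$, and at most $Cn^{1-1/d}$ if
$d\geq3$. In $\R^d$,
\[
 \Prob(\xi>r)\leq(2\kappa_d)^{-1/2}(r/2)^{-d/2},\qquad r>0,
\]
where $\kappa_d$ is the volume of the unit ball. In particular, for $d=2$ and
$\alpha>0$, the moment $\E\,\xi^\alpha$ is finite if and only if $\alpha<1$.
\end{theorem}

The proof, in Appendix~\ref{a:greedy}, does not use the Coulomb force. It bounds
the variance of a linear statistic of the points that are still free. It refines
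the monotonicity argument of \citet{HPPS}, and it follows the segregation picture
for two-type annihilation of \citet{BL}.

\section{Other models and properties}\label{s:other}

\subsection{Sticky particles}

Now let colliding particles merge, the new particle carrying the sum of their
masses. Given a symmetric kernel $K>0$, choose the couplings
$c_{ij}=K(m_i,m_j)\,m_im_j/(m_i+m_j)$, so that $\lambda_{ij}=K(m_i,m_j)$. The
choice $K(m,m')=m+m'$ gives the overdamped Newtonian dynamics
\begin{equation}\label{e:newton}
 \dot\x_i=\sum_{j\neq i}m_jF_{\x_j}(\x_i).
\end{equation}

\begin{corollary}\label{c:coal}
Start from deterministic masses at i.i.d.\ uniform positions. Then the masses form
the Marcus--Lushnikov process with kernel $K$, that is, the Markov chain in which
each pair merges at rate $K(m_i,m_j)$. Given their history up to time $t$, the
positions at time $t$ are i.i.d.\ uniform. In particular, \eqref{e:newton} realizes
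the additive coalescent in every dimension $d\geq2$.
\end{corollary}

Known limit theorems for these chains therefore apply to the deterministic
dynamics. For $n$ initial masses $1/n$ under \eqref{e:newton}, the cluster sizes
follow Smoluchowski's equation with additive kernel as $n\to\infty$, at all fixed
times \citep{Ald,Nor}. At time $\frac12\log n+s$, the ranked masses converge to the
standard additive coalescent \citep{AP}.

The additive coalescent was studied as a model of gravitational clustering by
\citet{SP}, and it appears in one-dimensional sticky particle systems \citep{Ber}.
Smoluchowski's equation has also been derived from Brownian particles in a dilute
limit \citep{LN,HR}. We know of no earlier exact realization by a deterministic
flow in dimension two or more.

\subsection{Repulsion within a colour}

Repulsion between particles of the same colour corresponds to negative couplings.
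The backward flow can then reach a collision in finite time, and the proof of
Proposition~\ref{p:uniform} breaks down. Our results give no bound on the cost of
that variant.

\section{Conclusion}\label{s:conclusion}

The contact term of the Coulomb force makes attractive dynamics exactly solvable
from uniform initial data. For two colours, this yields a matching of optimal order
in every dimension $d\geq2$, with a sharp constant and a limit law in dimension
two. For sticky particles, it yields the additive coalescent.

Three questions remain. The first is the cost of the variant with repulsion. The
second is the construction of the dynamics in $\R^d$, $d\geq3$, from two Poisson
processes. The third is whether the bounds of Theorem~\ref{t:greedy} are attained,
namely the factor $\log n$ for $d=2$ and the exponent $d/2$ for $d\geq3$.

\appendix
\section{Proofs}\label{s:proofs}

\subsection{Proofs of Propositions~\ref{p:uniform} and~\ref{p:collision},
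Theorem~\ref{t:main} and Corollary~\ref{c:coal}}\label{a:exact}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
Let $H=\sum_{i<j}c_{ij}g(\x_i,\x_j)$, so that \eqref{e:flow} reads
$m_i\dot\x_i=\nabla_iH$. Along the backward flow, $H$ is nonincreasing. The sublevel
sets of $H$ are compact subsets of $\Omega$, because $g$ is nonnegative and blows up
on the diagonal. The backward flow therefore exists for all times, from every point
of $\Omega$. It follows that the time-$t$ map is a diffeomorphism from $\{\tau>t\}$
\emph{onto} $\Omega$, a set of full measure.

On $\Omega$ we have $\operatorname{div}b=\sum_i\sum_{j\neq i}c_{ij}/m_i=\Lambda$. By
Liouville's formula, the Jacobian of the time-$t$ map is $e^{\Lambda t}$. A change
of variables gives the first claim. By Minkowski's integral inequality, the
left-hand side of \eqref{e:occ} is at most
\[
 \int_0^\infty\big\|\Psi(\mathsf X(t))\one_{\{\tau>t\}}\big\|_p\dd t
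 =\|\Psi(\mathsf X(0))\|_p\int_0^\infty e^{-\Lambda t/p}\dd t .
\]
For $p=1$ there is equality, by Tonelli's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:collision}]
By Proposition~\ref{p:uniform}, $\tau$ is almost surely finite. Since $|b|$ is
integrable on $\Sph^N$, \eqref{e:occ} shows that the trajectory has finite expected
length. It therefore has a limit $\mathsf X(\tau)$ almost surely.

Let $f\in C^1(\Sph^N)$ and write $\langle f\rangle$ for its integral. Write
$\langle f\rangle_{ij}$ for its mean when $\x_i=\x_j$ and the $N-1$ free positions
are i.i.d.\ uniform. Apply \eqref{e:contact} in the variable $\x_i$ to each term of
\eqref{e:flow}. This gives
\begin{equation}\label{e:generator}
 \langle b\cdot\nabla f\rangle
 =\sum_i\sum_{j\neq i}\frac{c_{ij}}{m_i}
   \big(\langle f\rangle_{ij}-\langle f\rangle\big)
 =\sum_{i<j}\lambda_{ij}\langle f\rangle_{ij}-\Lambda\langle f\rangle .
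\end{equation}
For $\theta\geq0$, we have along the trajectory
\[
 e^{-\theta\tau}f(\mathsf X(\tau))=f(\mathsf X(0))
 +\int_0^\tau e^{-\theta t}\,(b\cdot\nabla f-\theta f)(\mathsf X(t))\dd t .
\]
Take expectations, and use Proposition~\ref{p:uniform} and \eqref{e:generator}:
\[
 \E\big[e^{-\theta\tau}f(\mathsf X(\tau))\big]
 =\langle f\rangle
  +\frac{\langle b\cdot\nabla f\rangle-\theta\langle f\rangle}{\Lambda+\theta}
 =\frac{\Lambda}{\Lambda+\theta}
   \sum_{i<j}\frac{\lambda_{ij}}{\Lambda}\langle f\rangle_{ij}.
\]
This identifies the joint law of $\tau$ and $\mathsf X(\tau)$. Under the law
$\langle\cdot\rangle_{ij}$, almost surely no pair other than $\{i,j\}$ coincides,
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:coal}]
During stage $k$, the system \eqref{e:two} is \eqref{e:flow} with unit masses,
$c_{ij}=1$ for opposite colours, and $c_{ij}=0$ otherwise. Thus $\Lambda=2k^2$.

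Suppose that stage $k$ starts from i.i.d.\ uniform positions, independent of the
times, places and labels of the earlier collisions. This holds for $k=n$. By
Proposition~\ref{p:collision}, the stage ends with a single red--blue collision.
The duration $\tau_k$, the colliding pair, the point $\mathbf Z_k$ and the remaining
positions are independent, with the stated laws. They are jointly independent of
the earlier collisions. So the hypothesis holds for stage $k-1$, and downward
induction proves (i) and (ii).

For (iii), condition on the collisions before stage $k$, and suppose that this stage
starts at a time $s\leq t$. By Proposition~\ref{p:uniform}, given $\tau_k>t-s$, the
positions at time $t$ are i.i.d.\ uniform.

For sticky particles, the induction is the same, except that the common position
is kept and is not part of the recorded history. Proposition~\ref{p:collision} then
gives exactly the holding times and transition probabilities of the
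Marcus--Lushnikov process.
\end{proof}

\subsection{Proof of Lemma~\ref{l:force} and estimates on a truncated force}
\label{a:force}

\begin{proof}[Proof of Lemma~\ref{l:force}]
Split $S_k$ according to whether $\dist(\x,\mathbf Y_j)$ is smaller or larger than
$\rho=k^{-1/d}$. Both parts are centred. The far part has second moment
$k\int_{r>\rho}\varphi^2V'$. This is at most $Ck^{2-2/d}$ for $d\geq3$, and at most
$Ck\log(k+1)$ for $d=2$. Since $\varphi V'\leq1$, the near part has first moment at
most $k\rho=k^{1-1/d}$. For $d=2$, by \eqref{e:vbe}, its moment of order $3/2$ is at
most $Ck\int_0^\rho r^{-1/2}\dd r\leq Ck^{3/4}$.
\end{proof}

For the rest of this subsection, let $d=2$, $\delta\in(0,1/4)$ and
$\ell=n^{\delta-1/2}$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to
$0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
$F^\ell_\y(\x)=\chi(\dist(\x,\y)/\ell)F_\y(\x)$. Its derivatives of order $j$ are
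bounded by $C_j(\dist(\x,\y)+\ell)^{-1-j}$.

For a configuration of $m$ red and $m$ blue points, let $A=\sum_iF_{\x_i}$ and
$B=\sum_jF_{\y_j}$. Define $A^\ell$ and $B^\ell$ in the same way from $F^\ell$, and
put
\[
 \mathcal E=B^\ell-A^\ell,\qquad
 \Gamma=\sup_\Sph|\nabla A^\ell|+\sup_\Sph|\nabla B^\ell|,\qquad
 R_i=\frac{\mathrm d}{\mathrm dt}\big[\mathcal E(\x_i)\big]+m\,\mathcal E(\x_i).
\]
The derivative is taken along \eqref{e:two}, so that $R_i$ is a function of the
configuration.

\begin{lemma}\label{l:static}
Let $n$ be large, let $1\leq m\leq n$, and let the $2m$ points be i.i.d.\ uniform.
Then
\begin{align}
 \E|(B-B^\ell)(\x_1)|&\leq C\sqrt{m(1+\delta\log n)},\label{e:s1}\\
 \|\Gamma\|_6&\leq C_\delta\,n^{1-\delta/2},\label{e:s2}\\
 \|R_1\|_{6/5}&\leq C_\delta\,n^{3/2-\delta/2}\sqrt{\log n}.\label{e:s3}
\end{align}
\end{lemma}

\begin{proof}
Only points within distance $2\ell$ of $\x_1$ contribute to \eqref{e:s1}. Those
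within distance $n^{-1/2}$ contribute at most $mn^{-1/2}\leq\sqrt m$ in $L^1$. The
others form a centred sum with second moment at most $Cm\log(2\ell\sqrt n)$. This
proves \eqref{e:s1}.

Let $q=\max(6,2/\delta)$. Since $\int F^\ell_\y(\x)\dd\y=0$ for all $\x$, the
derivatives of $A^\ell$ at a fixed point are centred sums. For $j=1,2$,
\eqref{e:ros} and $n\ell^2\geq1$ give
\[
 \|\nabla^jA^\ell(\x)\|_q
 \leq C_q\big(\sqrt m\,\ell^{-j}+(m\ell^2)^{1/q}\ell^{-1-j}\big)
 \leq C_q\sqrt n\,\ell^{-j}.
\]
Morrey's inequality on caps of radius $\ell$ yields
$\sup|w|^q\leq C_q\ell^{-2}\int_\Sph(|w|^q+\ell^q|\nabla w|^q)$ for smooth $w$.
Apply it to $\nabla A^\ell$ and $\nabla B^\ell$. We get
$\|\Gamma\|_q\leq C_q\sqrt n\,\ell^{-1-2/q}\leq C_qn^{1-\delta+1/q}$, which proves
\eqref{e:s2}.

For \eqref{e:s3}, condition on $\x_1$ and set $f(\z)=F^\ell_\z(\x_1)$. This function
is smooth, has integral zero, and vanishes near $\x_1$. We have
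$\mathcal E(\x_1)=\sum_jf(\y_j)-\sum_if(\x_i)$, and
\[
 \frac{\mathrm d}{\mathrm dt}\big[\mathcal E(\x_1)\big]
 =\nabla\mathcal E(\x_1)\cdot B(\x_1)
 +\sum_{i,j}\nabla f(\y_j)\cdot F_{\x_i}(\y_j)
 -\sum_{i,j}\nabla f(\x_i)\cdot F_{\y_j}(\x_i).
\]
Define $h(\z,\z')=\nabla f(\z')\cdot F_\z(\z')-f(\z)$. Its integral in $\z'$ is
zero by \eqref{e:contact}. Its integral in $\z$ is zero because $F$ and $f$ are
centred. Substituting $h$ in the two double sums produces the term
$m\sum_if(\x_i)-m\sum_jf(\y_j)=-m\,\mathcal E(\x_1)$. Therefore
\begin{equation}\label{e:R}
 R_1=\nabla\mathcal E(\x_1)\cdot B(\x_1)
 +\sum_{i,j}\big(h(\x_i,\y_j)-h(\y_j,\x_i)\big).
\end{equation}

By H\"older's inequality, the first term in \eqref{e:R} has $L^{6/5}$ norm at most
$\|\Gamma\|_6\|S_m\|_{3/2}$. By \eqref{e:s2} and Lemma~\ref{l:force}, this is bounded
as in \eqref{e:s3}.

Next, consider the terms with $i=1$. We have
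$|h(\x_1,\z)|\leq C(\dist(\x_1,\z)+\ell)^{-3}$ and $h(\z,\x_1)=-f(\z)$, and both
are centred in $\z$. Their sums over $j$ have $L^2$ norms at most
$C\sqrt m\,\ell^{-2}\leq Cn^{3/2-2\delta}$ and $C\sqrt{n\log n}$, respectively.

Finally, consider the terms with $i\geq2$, and let $3/2\leq p<2$. Since
$\int|F_\z(\z')|^p\dd\z\leq C_p$ and $\int|f|^p\leq C_p$, we have
\[
 \iint|h|^p\leq C_p\Big(1+\int|\nabla f|^p\Big)\leq C_p\,\ell^{2-2p}.
\]
Apply \eqref{e:vbe} to the sum over $i$, given the blue points. Then apply it to the
sum over $j$, given $\x_i$. Each of the two double sums has $L^p$ norm at most
\[
 C_p\,(m^2\ell^{2-2p})^{1/p}\leq C_p\,n^{1+1/p-2\delta(1-1/p)}.
\]
The exponent tends to $3/2-\delta$ as $p\uparrow2$. It is thus at most
$3/2-\delta/2$ for a suitable $p=p(\delta)$, which proves \eqref{e:s3}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cost} (cost)}\label{a:cost}

By Theorem~\ref{t:main}(ii), inequality \eqref{e:occ} applies to stage $m$ with
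$\Lambda=2m^2$. We use it repeatedly, always for functions of the configuration
that do not depend on the labelling. In a uniform configuration of $m$ pairs, the
speed of each of the $2m$ particles has the law of $|S_m|$. The case $p=1$ of
\eqref{e:occ} therefore gives \eqref{e:length}. Lemma~\ref{l:force} then gives the
bound for $d\geq3$.

From now on, $d=2$. The case $p=3/2$ of \eqref{e:occ} gives
\begin{equation}\label{e:L32}
 \|\mathcal L_n\|_{3/2}\leq\frac32\sum_{m\leq n}\frac{\|S_m\|_{3/2}}m
 \leq C\sqrt{n\log n}.
\end{equation}
Relabel the particles so that $\x_k(t)$ and $\y_k(t)$ are the two that collide at
the end of stage $k$, at time $T_k=\tau_n+\dots+\tau_k$. Let $N(t)$ be the number of
pairs present at time $t$. The initial separation of pair $k$ is
\[
 D_k=\y_k(0)-\x_k(0)=\int_0^{T_k}\big(B_t(\x_k(t))-A_t(\y_k(t))\big)\dd t .
\]
Fix $\eta\in(0,1)$ and $\delta\in(0,1/4)$, and let $k_0=\lfloor\eta n\rfloor+1$.

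\paragraph{Step 1: the pairs that collide late.}
At most $2\eta n$ particles belong to pairs $k<k_0$. By H\"older's inequality, their
total speed is at most $(2\eta n)^{1/3}(\sum|v|^{3/2})^{2/3}$, where the sum is over
the velocities of all particles present. In a uniform configuration of $m$ pairs,
this quantity has mean at most $(2\eta n)^{1/3}(2m)^{2/3}\|S_m\|_{3/2}$. Hence
\begin{equation}\label{e:late}
 \E\sum_{k<k_0}|D_k|
 \leq C(\eta n)^{1/3}\sqrt{\log n}\sum_{m\leq n}m^{-5/6}
 \leq C\eta^{1/3}\sqrt{n\log n}.
\end{equation}

\paragraph{Step 2: reduction to the truncated field.}
For $k\geq k_0$, let $e_k(t)=\mathcal E_t(\x_k(t))$. Then
\[
 B(\x_k)-A(\y_k)-e_k
 =(B-B^\ell)(\x_k)-(A-A^\ell)(\y_k)+\big(A^\ell(\x_k)-A^\ell(\y_k)\big).
\]
We take norms, integrate over $[0,T_k]$, sum over $k\geq k_0$, and take
expectations. By \eqref{e:occ}, \eqref{e:s1} and the symmetry between colours, the
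first two terms contribute at most
\[
 \sum_{m\leq n}\frac{2m}{2m^2}\,C\sqrt{m(1+\delta\log n)}
 \leq C\sqrt{n(1+\delta\log n)}.
\]
For the third term, $\dist(\x_k(t),\y_k(t))$ is at most the combined length of the
two trajectories, since they end at the same point. Its contribution is thus at
most $\E[\mathcal L_n\int_0^{T_{k_0}}\Gamma_t\dd t]$. By \eqref{e:occ} and
\eqref{e:s2},
\[
 \Big\|\int_0^{T_{k_0}}\Gamma_t\dd t\Big\|_3
 \leq\sum_{m\geq k_0}\frac{3}{2m^2}\,C_\delta\,n^{1-\delta/2}
 \leq C_{\eta,\delta}\,n^{-\delta/2}.
\]
Together with \eqref{e:L32} and H\"older's inequality, this shows that
\begin{equation}\label{e:step2}
 \limsup_{n\to\infty}\frac1{\sqrt{n\log n}}\,
 \E\sum_{k\geq k_0}\Big|D_k-\int_0^{T_k}e_k\Big|\leq C\sqrt\delta .
\end{equation}

\paragraph{Step 3: the field along a trajectory.}
The function $e_k$ has no jump at a collision, because the two particles removed
contribute opposite amounts to $\mathcal E$. It is absolutely continuous, because
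$F^\ell$ is smooth and the trajectories have finite length. By the definition of
$R_k$, it solves $\dot e_k=-Ne_k+R_k$. Solving backwards from $T_k$ gives
\[
 e_k(t)=e^{\int_t^{T_k}N}e_k(T_k)-\int_t^{T_k}e^{\int_t^sN}R_k(s)\dd s .
\]
Set $W_k=\int_0^{T_k}\exp(\int_t^{T_k}N)\dd t$ and $Q_k=e_k(T_k)$. For $k\geq k_0$
we have $W_k\leq W_{k_0}$, and therefore
\begin{equation}\label{e:duhamel}
 \Big|\int_0^{T_k}e_k-W_kQ_k\Big|\leq W_{k_0}\int_0^{T_k}|R_k| .
\end{equation}
Now $W_{k_0}\leq T_{k_0}\exp(\sum_{m\geq k_0}m\tau_m)$. By Theorem~\ref{t:main}(i),
for large $n$,
\[
 \|T_{k_0}\|_{12}\leq\frac{C}{\eta n},\qquad
 \E\exp\Big(12\sum_{m=k_0}^nm\tau_m\Big)
 =\prod_{m=k_0}^n\Big(1-\frac6m\Big)^{-1}\leq C_\eta .
\]
Thus $\|W_{k_0}\|_6\leq C_\eta/n$. Next, apply \eqref{e:occ} in each stage
$m\geq k_0$ to the sum of $|R_i|$ over the $m$ red particles present. By
\eqref{e:s3},
\[
 \Big\|\sum_{k\geq k_0}\int_0^{T_k}|R_k|\Big\|_{6/5}
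 \leq\sum_{m=k_0}^n\frac{C_\delta}{m}\,n^{3/2-\delta/2}\sqrt{\log n}
 \leq C_{\eta,\delta}\,n^{3/2-\delta/2}\sqrt{\log n}.
\]
By H\"older's inequality, the sum of \eqref{e:duhamel} over $k\geq k_0$ has
expectation $o(\sqrt{n\log n})$. With \eqref{e:step2}, we obtain
\begin{equation}\label{e:step3}
 \limsup_{n\to\infty}\frac1{\sqrt{n\log n}}\,
 \E\sum_{k\geq k_0}|D_k-W_kQ_k|\leq C\sqrt\delta .
\end{equation}

\paragraph{Step 4: the laws of $Q_k$ and $W_k$.}
The vector $Q_k$ is the field $\mathcal E$ created at $\mathbf Z_k$ by the $2(k-1)$
survivors. By Theorem~\ref{t:main}(i) and (ii), it is independent of $W_k$. Given
$\mathbf Z_k$, it is a sum of $2(k-1)$ i.i.d.\ rotation-invariant tangent vectors.
Each of them is bounded by $C/\ell$ and has second moment
\[
 \int\chi(r/\ell)^2\varphi(r)^2V'(r)\dd r
 =\frac{\log(1/\ell)}{2\pi}+O(1)=\frac{(1-2\delta)\log n}{4\pi}+O(1).
\]
Let $k/n\to u\in[\eta,1]$. Since $1/\ell=o(\sqrt{k\log n})$, Lindeberg's theorem
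gives
\[
 \sqrt{\frac{4\pi}{n\log n}}\,|Q_k|\ \xrightarrow{\ \mathrm{law}\ }\
 \sqrt{(1-2\delta)u}\;|G| ,
\]
and the left-hand side is bounded in $L^2$, uniformly in $k$.

The variable $j\tau_j$ has mean $1/(2j)$ and variance $1/(4j^2)$. By Kolmogorov's
maximal inequality,
$\sum_{j=k}^mj\tau_j=\frac12\log(m/k)+o(1)$ in probability, uniformly in
$k\leq m\leq n$. Hence $\exp(\int_t^{T_k}N)=(1+o(1))\sqrt{m/k}$ uniformly for $t$ in
stage $m$, and
\[
 nW_k=(1+o(1))\,n\sum_{m=k}^n\tau_m\sqrt{m/k}
 \ \longrightarrow\ \int_u^1\frac{\sqrt{s/u}}{2s^2}\dd s
 =u^{-1/2}\big(u^{-1/2}-1\big)
\]
in probability. Here we used that $n\sum_m\tau_m\sqrt{m/k}$ has variance
$O_\eta(1/n)$.

\paragraph{Step 5: conclusion.}
Let $J$ be uniform on $\{1,\dots,n\}$ and independent of the points. Set
\[
 \Xi_n=\sqrt{\frac{4\pi n}{\log n}}\,|D_J|,\qquad
 \Xi_n'=\sqrt{\frac{4\pi n}{\log n}}\,W_J|Q_J|\,\one_{\{J\geq k_0\}} .
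\]
By exchangeability of the red points, $|D_J|$ has the law of
$|\mathbf X_1-\mathbf Y_{\pi(1)}|$. By \eqref{e:late} and \eqref{e:step3},
\[
 \limsup_{n\to\infty}\E|\Xi_n-\Xi_n'|\leq C\big(\eta^{1/3}+\sqrt\delta\big).
\]
By Steps 3 and 4, $\Xi_n'$ is bounded in $L^2$ and converges in law to
$\sqrt{1-2\delta}\,(U^{-1/2}-1)|G|\one_{\{U>\eta\}}$. It therefore converges in the
$1$-Wasserstein distance. Letting $\eta$ and $\delta$ tend to zero, we conclude that
$\Xi_n$ converges to $(U^{-1/2}-1)|G|$ in that distance, hence in law and with its
mean. The mean of the limit is $\sqrt{\pi/2}$, so
\[
 \E\,\mathcal C_n=n\,\E|D_J|
 \sim n\sqrt{\frac{\log n}{4\pi n}}\sqrt{\frac\pi2}=\sqrt{\frac{n\log n}8}.
 \tag*{$\square$}
\]

\subsection{Proof of Theorem~\ref{t:greedy} (greedy matching)}\label{a:greedy}

Consider a finite configuration in which the red--blue distances are distinct. Stop
the greedy rule once all pairs at distance at most $r$ have been examined. Let
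$\sigma_r$ be the counting measure of the free red points minus that of the free
blue points.

\begin{lemma}\label{l:one}
Adding one red point increases $\sigma_r$ by a single Dirac mass. Adding one blue
point decreases it by a single Dirac mass.
\end{lemma}

\begin{proof}
Run the rule simultaneously with and without the added red point. We claim that at
each step the two sets of free points differ by exactly one point $\z$, which is
either red and free only in the first run, or blue and free only in the second.
This holds initially. A pair not containing $\z$ is treated identically in both
runs. A pair containing $\z$ changes nothing unless its other point $\z'$ is free.
In that case, it is matched only in the run where $\z$ is free, and $\z'$ becomes the
new discrepancy, with the other colour and in the other run. This proves the claim.
Both alternatives increase $\sigma_r$ by $\delta_\z$. The blue case is symmetric.
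\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:greedy}]
Let $O\subset\Sph$ be a cap of radius $r/2$, and let $M=\sigma_r(O)$. By the symmetry
between colours, $\E M=0$. The Efron--Stein inequality \citep[Section~3.1]{BLM}
states that $\Var M\leq\sum_i\E(M-M_i)^2$ whenever $M_i$ does not depend on the
$i$th of the $2n$ points. Take for $M_i$ the value obtained after deleting that
point. By Lemma~\ref{l:one}, $|M-M_i|=\one_O(\z_i)$ for a point $\z_i$ that depends
on the sample in a rotation-equivariant way. So $\z_i$ is uniform, and
$\Var M\leq2nV(r/2)$.

The cap $O$ cannot contain free points of both colours, so $|M|$ is the number of
free points in $O$. Let $\nu_r$ be the expected number of greedy pairs longer than
$r$. By rotation invariance,
\[
 2\nu_rV(r/2)=\E|M|\leq\sqrt{2nV(r/2)},
\]
which is the first claim. The expected cost is at most
$\int_0^{r_*}\min(n,C\sqrt n\,r^{-d/2})\dd r$, which gives the stated bounds.

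For Poisson processes, work first on a flat torus of side $L>2r$, and let $O$ be a
ball of radius $r/2$, with volume $|O|=\kappa_d(r/2)^d$. The Poincar\'e inequality
for Poisson processes \citep[Chapter~18]{LP} bounds $\Var M$ by the integral, over
the position and colour of an added point, of the mean squared change in $M$. By
Lemma~\ref{l:one} and translation invariance, this integral is $2|O|$. The Mecke
formula gives $\E|M|=2|O|\,\Prob_L(\xi>r)$. Hence
$\Prob_L(\xi>r)\leq(2|O|)^{-1/2}$.

It remains to let $L\to\infty$. In both the greedy and the stable matching, an edge
is present if and only if no shorter adjacent edge is present. For a point at the
origin, the event $\{\xi>r\}$ is thus determined by the red--blue walks from the
origin whose edge lengths are decreasing and at most $r$. If such a walk leaves the
ball of radius $jr$, erasing its loops yields a self-avoiding one with at least $j$
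edges. By the Mecke formula, this has probability at most $(\kappa_dr^d)^j/j!$.
Otherwise, $\{\xi>r\}$ is decided by the points within distance $(j+1)r$, in the
same way on a large torus and in $\R^d$. Letting $L\to\infty$ and then $j\to\infty$
proves the tail bound. For $d=2$, it gives $\E\,\xi^\alpha<\infty$ for $\alpha<1$,
while $\E\,\xi=\infty$ by \citet{HPPS}.
\end{proof}

\end{document}
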